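# ANALYTIC HYPOELLIPTICITY IN DIMENSION TWO BY THE MAXIMUM PRINCIPLE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Christ proved that a sum of squares of two analytic vector fields in $\mathbb R^2$ is not analytic hypoelliptic when an associated family of ordinary differential operators has a nonlinear eigenvalue. We give a short proof in which the maximum principle replaces all parametrix constructions. A separate argument shows that an eigenvalue always exists outside the Grušin case, which removes the genericity assumption from his necessary condition.

## CONTENTS

1. Introduction
2. Coordinates and scaling
3. Preliminary lemmas
4. Necessity: The maximum principle
5. Existence of nonlinear eigenvalues
6. Comments

## 1. INTRODUCTION

Let $X_1,X_2$ be real vector fields with analytic coefficients near $p\in\mathbb R^2$, whose Lie algebra spans the tangent space at $p$. What can prevent $L=X_1^2+X_2^2$ from being analytic hypoelliptic? The main theorem of Christ's paper [6] identifies the obstruction as a nonlinear eigenvalue. The present paper contains:

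- A short, self-contained proof of that theorem (Sections 2–4).
- An independent solution of the eigenvalue problem, which [6] solves generically and in special cases (Section 5).

Two definitions are needed for the statements.

**Definition.** Coordinates $(x,t)$ centered at $p$ are *canonical* if
$$X_j=a_j\partial_x+b_j\tilde\Theta\,\partial_t,\qquad \tilde\Theta(x,t)=x^{m-1}+\sum_{k=0}^{m-3}\beta_k(t)x^k,$$
where $a_j,b_j,\beta_k$ are real and analytic, $a_1b_2-a_2b_1\ne0$, and $\beta_k(0)=0$.

Such coordinates always exist. If every $\beta_k\equiv0$, put $Q=x^{m-1}$. Otherwise put
$$q=\min_k\frac{\operatorname{ord}_0\beta_k}{m-1-k},\qquad c_k=\lim_{t\to0^+}\frac{\beta_k(t)}{t^{(m-1-k)q}},\qquad Q(x,z)=x^{m-1}+\sum_{k=0}^{m-3}c_kz^{m-1-k}x^k.$$
In this second case some $c_k$ is nonzero.

**Definition.** $E(Q)$ is the set of $z\in\mathbb C$ for which $\mathcal L_z=-\partial_x^2+Q(x,z)^2$ annihilates a nonzero Schwartz function on $\mathbb R$.

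The object $NE(L,p)$ of [6] is $E(Q)$ taken modulo real dilations. The following is therefore Theorem 1.4 of [6].

**Theorem 1.1.** *If $E(Q)\ne\emptyset$, then $L$ is analytic hypoelliptic in no neighborhood of $p$. In fact there is a smooth function $u$ near $p$ such that $Lu$ is analytic at $p$ but $u$ is not.*

Our second result establishes Conjecture 1.5 of [6].

**Theorem 1.2.** *Let $Q(x,z)$ be a real homogeneous polynomial of degree $m-1\ge1$, monic in $x$. If $Q$ is not a power of a linear form, then $E(Q)\neq\emptyset$.*

**Corollary 1.3.** *If $L$ is analytic hypoelliptic near $p$, then $\tilde\Theta\equiv x^{m-1}$ in canonical coordinates.*

Thus Theorem 1.6 of [6] holds with exceptional set $\{0\}$. The converse of the corollary is due to Grušin [7] (see [6, Theorem 1.2]), and the two together give Conjecture 1.1 of [6].

Our proof of Theorem 1.1 starts as Christ's does. Analytic hypoellipticity yields solutions $u$ of a rescaled equation with a small parameter $h$. They are holomorphic in one variable $s$, and of size roughly at most $e^{C|\operatorname{Im}s|/h}$. The difficulty is to improve this bound. In [6] this takes a partial Fourier transform, an induction over frequency intervals, and two constructions of exponentially accurate solutions of adjoint equations. Part of that argument is only outlined, with reference to an earlier paper.

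We use none of these steps. At a point where $e^{-\phi/h}\|u\|$ is largest, $h\partial_s$ acts on $u$ like a number, so the partial differential equation becomes an ordinary one. A quadratic weight $\phi$ then bounds $u$ on rays near the real axis. The sector between these rays has opening less than $\pi$, so the Phragmén–Lindelöf argument crosses all the eigenvalues at once. A second weight finishes the proof.

I know of no proof of Theorem 1.1 in this generality besides that of [6]. For particular planar operators, singular solutions are constructed by Métivier [10] and Chinni [4]. Existence theorems for related nonlinear eigenvalue problems appear in [3], [5], [14], [18]. I have not found Theorem 1.2 in the literature, but I have not seen the text of the recent preprint [2] on two squares in two variables. The sources of individual devices are listed in Section 6.

## 2. COORDINATES AND SCALING

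One of the two fields, say $X_1$, is nonzero at $p$. In suitable analytic coordinates, $X_1=\partial_x$ and $X_2=a\partial_x+f\partial_t$. Here $f(x,0)\not\equiv0$, since otherwise all brackets would be tangent to $\{t=0\}$. By Weierstrass preparation, $f$ is a unit times a monic polynomial in $x$ whose lower coefficients vanish at $t=0$. A substitution $x\mapsto x+g(t)$ removes the second coefficient and gives canonical coordinates.

In [6] one asks instead that the pairs $\{X_1,X_2\}$ and $\{\partial_x,\tilde\Theta\partial_t\}$ be analytic linear combinations of each other. This is the same condition: the two matrices are mutually inverse where $\tilde\Theta\ne0$, hence everywhere.

Integration by parts shows that $E(Q)$ contains no real number. In particular $E(x^{m-1})=\emptyset$. In Sections 2–4 we may therefore assume that some $\beta_k\not\equiv0$, so that $m\ge3$ and $q\ge1/(m-1)$. Since $c_k=0$ unless $(m-1-k)q$ is an integer,
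$$\Theta(y,s)=y^{m-1}+\sum_kc_ks^{(m-1-k)q}y^k$$
is a real polynomial. For $\lambda\ge1$ put
$$y=\lambda x,\qquad s=\lambda^{1/q}t,\qquad h=\lambda^{1/q-m}\le\lambda^{-1},\qquad D=-i\partial_y,\qquad\Lambda=1+ih\partial_s.$$
Then $\lambda^mt=s/h$, and
$$e^{is/h}\circ(-\lambda^{-2}L)\circ e^{-is/h}=\sum_{j=1}^2(a_jD-b_j\Theta_\lambda\Lambda)^2,\tag{2.1}$$
where $\Theta_\lambda(y,s)=\lambda^{m-1}\tilde\Theta(x,t)$. As $\lambda\to\infty$, the coefficients of the polynomial $\Theta_\lambda(\cdot,s)$ converge to those of $\Theta(\cdot,s)$, locally uniformly in $s\in\mathbb C$.

## 3. PRELIMINARY LEMMAS

Besides textbook analysis, we use two standard theorems.

- *Hörmander's theorem* [9]. Under the bracket hypothesis, a distribution $u$ is smooth wherever $Lu$ is smooth.
- *The analytic Fredholm theorem* [15, Theorem VI.14]. Let $K(r)$ be compact operators on a Hilbert space, holomorphic in $r$ on a connected open subset of $\mathbb C$. If $I+K(r)$ is invertible for one $r$, then it is invertible off a discrete set.

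Put $\varrho(y)=(1+y^2)^{(m-1)/2}$. Let $\mathcal H^0,\mathcal H^2$ be the Hilbert spaces of functions on $\mathbb R$ with norms given by
$$\|f\|_0=\|\varrho^{-1}f\|_{L^2},\qquad\|f\|_2^2=\sum_{k=0}^2\|\varrho^{1-k}D^kf\|_{L^2}^2.$$
The model for (2.1) is
$$A(s,\sigma)=\sum_{j=1}^2\big(a_j(0)D-\sigma b_j(0)\Theta(y,s)\big)^2:\ \mathcal H^2\to\mathcal H^0,\qquad s,\sigma\in\mathbb C.$$
Let $Z$ be the set of $s$ for which $A(s,1)$ is not invertible, and write $S_\theta=\{\sigma\neq0:|\arg\sigma|<\theta\}$.

**Lemma 3.1.**

1. *$Z$ is discrete. For $s\in Z$, the range of $A(s,1)$ is a proper closed subspace.*
2. *There is $\theta>0$ such that $A(s,\sigma)$ is invertible whenever $s\in\pm S_\theta$ and $\sigma\in S_\theta$.*
3. *If $E(Q)\ne\emptyset$, then $Z$ meets the open upper half plane.*

*Proof.* Let $s$ be real, and put $J(f)=\|Df\|_{L^2}^2+|\sigma|^2\|\Theta f\|_{L^2}^2$. For $\sigma>0$ the quadratic form of $A(s,\sigma)$ is at least $cJ$, because $a_1b_2-a_2b_1\ne0$. Rotating $\sigma$ changes the form by at most $C|\arg\sigma|J$. The constants do not depend on $s,\sigma$. Hence the real part of the form is at least $cJ/2$ for $\sigma$ in a fixed small sector $S_{\theta_0}$.

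For fixed $s,\sigma$, the form $J$ is equivalent to $\|Df\|_{L^2}^2+\|\varrho f\|_{L^2}^2$. By the Lax–Milgram lemma, for each $g\in\mathcal H^0$ the equation $A(s,\sigma)f=g$ has a unique solution with $Df,\varrho f\in L^2$. The equation itself then gives $\varrho^{-1}D^2f\in L^2$. So $A(s,\sigma)$ is invertible on $\mathbb R\times S_{\theta_0}$.

For complex $s$, the difference $A(s,\sigma)-A(0,\sigma)$ equals $g_1D+g_0$, where the $g_k$ are polynomials and $g_k/\varrho^{2-k}\to0$ at infinity. It is compact by Rellich's theorem. Thus $A(0,\sigma)^{-1}A(s,\sigma)-I$ is compact and holomorphic on $\mathbb C\times S_{\theta_0}$, and (1) follows.

For $r>0$, the substitution $y\mapsto r^qy$ shows that
$$A(s,\sigma)\text{ is invertible}\iff A(s/r,r^{mq}\sigma)\text{ is invertible}.\tag{3.1}$$
Take $\theta=\theta_0/(1+mq)$, and $s,\sigma$ as in (2). The family $A(s/r,r^{mq}\sigma)$, $r\in S_\theta$, is invertible when $s/r$ is real. It is therefore invertible off a discrete set, and so for some $r>0$. Now (3.1) gives (2).

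To prove (3), let $z\in E(Q)$. Then $z\ne0$, and $s=\exp(q^{-1}\log z)$ satisfies $\Theta(\cdot,s)=Q(\cdot,z)$. So $f''=\Theta^2f$ for some nonzero Schwartz function $f$. By complex conjugation we may assume $\operatorname{Im}s\ge0$.

For large $|y|$ we have $(|f|^2)''\ge y^{2m-2}|f|^2$, while $e^{-|y|^m/m}$ satisfies the opposite inequality. By comparison $f=O(e^{-c|y|^m})$, and the equation gives such bounds for $f''$ and $f'$. Completing the square,
$$A(s,\sigma)=\alpha\big[(D-\beta\sigma\Theta)^2+\gamma^2\sigma^2\Theta^2\big],\qquad\alpha,\gamma>0,\quad\beta\in\mathbb R.$$
Hence $A(s,1/\gamma)$ annihilates $f\exp(i\beta\gamma^{-1}\int_0^y\Theta)$. This function lies in $\mathcal H^2$, since $\operatorname{Im}\int_0^y\Theta$ has degree less than $m$. By (3.1), a positive multiple of $s$ belongs to $Z$. It is not real, because $Z\cap\mathbb R=\emptyset$. $\square$

Theorem 1.1 will be proved by refuting the following hypothesis.

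**(H)** *If $u$ is smooth near $0$ and $Lu$ is analytic at $0$, then $u$ is analytic at $0$.*

**Lemma 3.2.** *Assume* (H) *and fix $\xi\in\mathbb R$. There are $\delta,C,N>0$ such that for each $\lambda\ge1$ the equation*
$$LG=-\lambda^2e^{i\xi\lambda x-i\lambda^mt}$$
*has a holomorphic solution on $\{|x|,|t|<\delta\}$ satisfying, for real $x$,*
$$|\partial_x^k\partial_t^lG(x,t)|\le C\lambda^Ne^{C\lambda^m|\operatorname{Im}t|},\qquad k+l\le2.\tag{3.2}$$

*Proof.* Let $U=(-r,r)^2$ with $r$ small. For $\varphi\in C_0^\infty(U)$ we have, in $L^2$ norms,
$$\|\varphi\|\le2r\|\partial_x\varphi\|\le Cr\sum\|X_j\varphi\|,\qquad\sum\|X_j\varphi\|^2\le C\|\varphi\|\,\|L^*\varphi\|+C\|\varphi\|^2.$$
So $\|\varphi\|\le C\|L^*\varphi\|$. By duality there is a bounded operator $T$ on $L^2(U)$ with $LT=I$. By Hörmander's theorem and the closed graph theorem, $T$ is continuous from $C^\infty(\overline U)$ to $C^\infty(U)$. Define $G$ by applying $T$ to the given right-hand side. Then (3.2) holds on a fixed real neighborhood of $0$.

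Let $\mathcal B$ be the Banach space of bounded holomorphic functions on the unit bidisc. Let $\mathcal B_n$ consist of those $F\in\mathcal B$ for which the germ of $TF$ at $0$ extends holomorphically to the bidisc of radius $1/n$, with modulus at most $n$. These sets are convex and symmetric. They are closed, by Montel's theorem and the continuity of $T$, provided we require, as we shall, that the extension agree with $TF$ at all points of $U$ in that bidisc. By (H) they cover $\mathcal B$. By Baire's theorem, one of them contains a ball about $0$.

It follows that $G$ and its derivatives of order at most two are holomorphic and $O(e^{2\lambda^m})$ on a fixed bidisc, say of radius $3\delta$. The equation persists there if $\delta$ is small. For fixed real $x$, apply the two-constants theorem in the upper and lower halves of $\{|t|<2\delta\}$. When $|t|<\delta$, the harmonic measure of the semicircle is $O(|\operatorname{Im}t|)$. This gives (3.2). $\square$

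## 4. NECESSITY: THE MAXIMUM PRINCIPLE

Assume (H) and fix $\xi\in\mathbb R$. Expand $A(s,\sigma)=\sum_{l=0}^2A_l(s)\sigma^l$, and put $A(s,\Lambda)=\sum A_l(s)\Lambda^l$. All limits in this section are taken as $\lambda\to\infty$. We state two lemmas, deduce the theorem, and then prove the lemmas.

**Lemma 4.1.** *There are $C_0>0$ and, for large $\lambda$, holomorphic maps $u=u_\lambda:\{|s|<\delta\lambda^{1/q}\}\to\mathcal H^2$ such that, uniformly on compact subsets of $\mathbb C$,*
$$\Phi_\lambda(s):=h\log^+\|u(s)\|_2\le C_0|\operatorname{Im}s|+o(1),\tag{4.1}$$
$$\|A(s,\Lambda)u(s)-e^{i\xi y}\|_0\le o(1)\Big(1+\sum_{l=0}^2\|\Lambda^lu(s)\|_2\Big).\tag{4.2}$$

Write $s=s_1+is_2$. To a real polynomial $\phi(s_1,s_2)$ associate the function
$$\sigma_\phi=1+\partial_{s_2}\phi+i\,\partial_{s_1}\phi.$$

**Lemma 4.2.** *Suppose that $\Phi_\lambda\le\Psi+o(1)$ uniformly on a compact set $K$, where $\Psi$ is continuous. Let $\phi\ge0$ be a polynomial. Assume that each $s\in K$ with $\phi(s)\le\Psi(s)$ is an interior point of $K$ at which $A(s,\sigma_\phi(s))$ is invertible. Then $\|u\|_2=O(1)$ uniformly on $K\cap\{\phi=0\}$.*

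*Proof of Theorem 1.1.* By Lemma 3.1 there is $s_0\in Z$ with $\operatorname{Im}s_0>0$. The range of $A(s_0,1)$ is annihilated by a nonzero functional $f\mapsto\int fg$ with $\varrho g\in L^2$. Since $g\in L^1$, we can choose $\xi$ so that
$$\int e^{i\xi y}g(y)\,dy\ne0.\tag{4.3}$$
Let $u$ be given by Lemma 4.1 for this $\xi$.

*Step 1: $u$ is bounded at each point of a ray close to the real axis.* Put
$$\phi_0(s)=\tfrac14\big(\kappa^2s_1^2+(s_2-1)^2\big),\qquad K_0=\{\phi_0\le C_0s_2\},$$
where $0<\kappa<\theta/\sqrt{C_0}$. Then $K_0$ is a solid ellipse in the open upper half plane. On it,
$$\kappa|s_1|\le2\sqrt{C_0s_2}\le\sqrt{C_0}\,(1+s_2),\qquad\text{so}\qquad\sigma_{\phi_0}=\tfrac12(1+s_2+i\kappa^2s_1)\in S_\theta.$$

Given $\zeta=\zeta_1+i\zeta_2$ with $\zeta_2>0$, let $\phi(s)=\zeta_2\phi_0((s-\zeta_1)/\zeta_2)$. This weight vanishes at $\zeta$. The set $\{\phi\le C_0s_2\}$ is $\zeta_1+\zeta_2K_0$, and $\sigma_\phi\in S_\theta$ there. If $\zeta_2/|\zeta_1|$ is below a constant depending only on $K_0$ and $\theta$, this set lies in $\pm S_\theta$.

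By Lemma 3.1(2) we may then apply Lemma 4.2, with $\Psi=C_0s_2$ and $K$ a large closed upper half disc. We obtain $\|u(\zeta)\|_2=O(1)$, and hence $\Phi_\lambda(\zeta)\to0$.

*Step 2: $\Phi_\lambda\to0$ locally uniformly in the upper half plane.* Let $\Sigma=\{\eta<\arg s<\pi-\eta\}$, with $\eta>0$ so small that Step 1 applies on both edges. Fix $1<\mu<\pi/(\pi-2\eta)$. The harmonic function $H(s)=\operatorname{Re}\big((-is)^\mu\big)$ is at least $c|s|^\mu$ on $\Sigma$. Given $\varepsilon>0$, take any $R$ with $\varepsilon cR^\mu\ge C_0R$.

The functions $(\Phi_\lambda-\varepsilon H)^+$ are subharmonic in $\Sigma\cap\{|s|<R\}$, continuous on its closure, and uniformly bounded. They tend to zero at every boundary point: on the edges by Step 1, and on the arc and at the vertex by (4.1). Each is majorized by the integral of its boundary values against harmonic measure. By bounded convergence and Harnack's inequality, they tend to zero locally uniformly inside. Since $\varepsilon,\eta$ are arbitrarily small and $R$ is arbitrarily large, the claim follows.

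*Step 3: the contradiction.* Choose $r>0$ so that $K=\{|s-s_0|\le2r\}$ lies in the open upper half plane and the circle $\Gamma=\{|s-s_0|=r\}$ misses $Z$. The weight
$$\phi=(|s-s_0|^2-r^2)^2$$
vanishes exactly on $\Gamma$, where $\sigma_\phi=1$. By Step 2, Lemma 4.2 applies with $\Psi=0$. So $\|u\|_2=O(1)$ on $\Gamma$, and by the maximum principle inside $\Gamma$ as well.

Cauchy's inequalities give $\Lambda^lu(s_0)=u(s_0)+O(h)$ in $\mathcal H^2$. By (4.2), $A(s_0,1)u(s_0)\to e^{i\xi y}$ in $\mathcal H^0$. Integrating against $g$ contradicts (4.3). Thus (H) is false. $\square$

*Proof of Lemma 4.2.* If the conclusion fails, then $\max_Ke^{-\phi/h}\|u\|_2\to\infty$ along some sequence $\lambda\to\infty$. We may assume that the maxima are attained at points $s_\lambda\to s_*$. Then $M_\lambda=\|u(s_\lambda)\|_2\to\infty$, and eventually $\phi(s_\lambda)\le\Phi_\lambda(s_\lambda)$. Hence $\phi(s_*)\le\Psi(s_*)$. So $s_*$ is interior to $K$, and $A(s_*,\sigma_*)$ is invertible, where $\sigma_*=\sigma_\phi(s_*)$.

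Put $\ell=(\partial_{s_1}\phi-i\partial_{s_2}\phi)(s_\lambda)$ and $v(z)=e^{-\ell z}u(s_\lambda+hz)$. Since
$$\phi(s_\lambda+hz)=\phi(s_\lambda)+h\operatorname{Re}(\ell z)+O(h^2|z|^2),$$
maximality gives $\|v(z)\|_2\le CM_\lambda$ for $|z|\le h^{-1/2}$. By Cauchy's inequalities, $v'(0)$ and $v''(0)$ are $o(M_\lambda)$. As $1+i\ell\to\sigma_*$,
$$\Lambda^lu(s_\lambda)=(1+i\ell+i\partial_z)^lv(0)=\sigma_*^l\,u(s_\lambda)+o(M_\lambda),\qquad l\le2.$$
Invertibility and (4.2) now yield
$$cM_\lambda\le\|A(s_*,\sigma_*)u(s_\lambda)\|_0\le O(1)+o(M_\lambda),$$
which is impossible. $\square$

*Proof of Lemma 4.1.* We need only cut off the function $G$ of Lemma 3.2 in $x$. Fix $\chi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$$\varepsilon=\frac1{4mq},\qquad\chi_\lambda=\chi(\lambda^\varepsilon x),\qquad w=\lambda^mx^{2m}=\lambda^{-m}y^{2m},\qquad u=\chi_\lambda e^{-w}e^{is/h}G.$$
Since $h\log\lambda\to0$, (3.2) gives (4.1). By (2.1),
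$$B(e^{-w}e^{is/h}G)=e^{-w}e^{i\xi y},\qquad\text{where}\quad B=\sum_j(a_jD-b_j\Theta_\lambda\Lambda-ia_j\partial_yw)^2.$$

Let $s$ range over a compact set. The commutator $[B,\chi_\lambda]$ has coefficients bounded by a power of $\lambda$. It is supported where $\lambda^{-\varepsilon}\le|x|\le2\lambda^{-\varepsilon}$. There $w\ge\lambda^{1/(2q)}/h$, so $e^{-w}$ overwhelms the bound $e^{O(1/h)}$ coming from (3.2). Also $\chi_\lambda e^{-w}\to1$ boundedly and pointwise in $y$, and $\varrho^{-1}\in L^2$. Therefore
$$\|Bu-e^{i\xi y}\|_0=o(1).$$

In the region $|x|\le2\lambda^{-\varepsilon}$ we have, uniformly,
$$a_j-a_j(0)=o(1),\qquad b_j\Theta_\lambda-b_j(0)\Theta=o(\varrho),\qquad\partial_yw=2mx^my^{m-1}=o(\varrho).$$
The same bounds hold for the first derivatives of these functions in $y$ and $s$, while $\Theta$ and its first derivatives are $O(\varrho)$. Expand the squares in $B$, and move $D,\Lambda$ to the right using $[\Lambda,f]=ih\partial_sf$. On the support of $u$ this gives
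$$B-A(s,\Lambda)=\sum_{k+l\le2}o(\varrho^{2-k})\,D^k\Lambda^l.$$
Now (4.2) follows from the definition of the norms. $\square$

This completes the proof of Theorem 1.1.

## 5. EXISTENCE OF NONLINEAR EIGENVALUES

In this section $Q$ is any real homogeneous polynomial of degree $m-1\ge1$, monic in $x$, and $P(x,z)=\int_0^xQ(y,z)\,dy$.

**Lemma 5.1.** *There are solutions $\psi_z^+$ of $\mathcal L_z\psi=0$, real for real $z$, with $\psi^+_z\sim Q^{-1/2}e^{-P}$ as $x\to+\infty$. They decrease rapidly there with all derivatives, and $\psi_z^+(0)$ and $\partial_x\psi_z^+(0)$ are entire functions of $z$ of finite order.*

Since $Q(-x,-z)^2=Q(x,z)^2$, the function $\psi_z^-(x)=\psi_{-z}^+(-x)$ is a solution that decays at $-\infty$. The Wronskian
$$W(z)=\psi_z^+\partial_x\psi_z^--\psi_z^-\partial_x\psi_z^+$$
is entire, even, and of finite order, as one sees by evaluating at $x=0$. Its zeros belong to $E(Q)$.

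**Lemma 5.2.** *Let the distinct real zeros of $Q(\cdot,1)$ have multiplicities $n_1-1,\dots,n_N-1$, and put $b=\sum_\pm\int_0^\infty(|Q|-Q)(x,\pm1)\,dx$. Then*
$$W(0)=\frac2{\sin(\pi/2m)},\qquad\lim_{z\to+\infty}e^{-bz^m}W(z)=\frac2{\prod_{j=1}^N\sin(\pi/2n_j)}.$$

*Proof of Theorem 1.2.* Suppose that $W$ has no zeros. By Hadamard's theorem, $\log|W|$ is a polynomial on the real axis. Lemma 5.2 then forces $|W(z)|=W(0)e^{bz^m}$ for all real $z$, and
$$\prod_{j=1}^N\sin\frac\pi{2n_j}=\sin\frac\pi{2m}.\tag{5.1}$$
This excludes $N=0$. If $N=1$, then $n_1=m$, and $Q$ is a power of a linear form. It remains to exclude $N\ge2$.

Let $v$ be an extension of the $2$-adic valuation to the algebraic numbers, with $v(2)=1$. Put $\omega=e^{\pi i/n}$. Evaluating $X^n+1$ at $X=1$ gives $\prod_{k=1}^n(1-\omega^{2k-1})=2$. Each factor is divisible by $1-\omega$ in $\mathbb Z[\omega]$, so $0\le v(1-\omega)\le1/n$. Since $2\sin(\pi/2n)$ is $1-\omega$ times a root of unity,
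$$-1\le v\Big(\sin\frac\pi{2n}\Big)\le-1+\frac1n.$$
Thus (5.1) implies $\sum_j(1-1/n_j)\le1$. Every $n_j$ is at least $2$, so $N=2$ and $n_1=n_2=2$. Then (5.1) gives $m=3$.

In this case $Q(\cdot,1)$ is a quadratic with two real zeros, so $b=\int_{\mathbb R}(|Q|-Q)(x,1)\,dx>0$. But then $W(0)e^{bz^3}$ is not even, a contradiction. $\square$

*Proof of Lemma 5.1.* Let $R\ge1$, $|z|<R$ and $x\ge x_0=C_1R$, where $C_1$ is a large constant. Then $\operatorname{Re}Q>0$, and $g=Q^{-1/2}\partial_x^2(Q^{-1/2})$ is $O(x^{-m-1})$. We may therefore assume $\int_{x_0}^\infty|g|\le\frac12$. Solve
$$f(x)=1-\frac12\int_x^\infty\big(1-e^{2P(x,z)-2P(y,z)}\big)g(y)f(y)\,dy$$
by iteration. The solution is holomorphic in $z$ and does not depend on $R$. It satisfies $|f|\le2$, $|f'|\le|Q|$, and $f\to1$ at infinity.

Differentiation shows that $\psi_z^+=Q^{-1/2}e^{-P}f$ solves $\mathcal L_z\psi=0$. Continue it to $\mathbb R$ as a solution. Its Cauchy data at $x_0$ are $O(e^{CR^m})$. By Gronwall's inequality, its Cauchy data at $0$ are $O(e^{CR^{2m-1}})$. $\square$

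*Proof of Lemma 5.2.* We express $\log W$ as an integral, which concentrates at the real zeros of $Q$.

*Step 1: a Riccati equation.* Let $V$ be a nonconstant real polynomial. A solution of $r'+r^2=V^2$ on $[x-\ell,x]$ satisfies
$$r(x)\le\ell^{-1}+\max_{[x-\ell,x]}|V|,\tag{5.2}$$
by comparison with the supersolution $y\mapsto(y-x+\ell)^{-1}+\max|V|$.

There is exactly one nonnegative solution $r_V$ on $\mathbb R$. It exists as the increasing limit of the solutions on $[-n,\infty)$ that vanish at $-n$. It is unique because the difference $e$ of two such solutions obeys $|e|'\le-|e|^2$, and so blows up toward the left unless it is zero.

Put $r_V^*(x)=r_{V(-\cdot)}(-x)$ and
$$k_V=\tfrac12(r_V+r_V^*)-|V|.$$
If $V$ is replaced by $\ell V(x_0+\ell x)$ with $\ell>0$, then $r_V$, $r_V^*$ and $k_V$ transform in the same way.

Let $d(x)$ be the distance from $x$ to the complex zeros of $V$. We claim that
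$$\Big|r_V-|V|+\frac{V'}{2V}\Big|\le\frac C{d^2|V|},\qquad\text{and hence}\qquad|k_V|\le\frac C{d^2|V|},\tag{5.3}$$
where $C$ depends only on $\deg V$. The second bound follows from the first because the term $V'/2V$ has the opposite sign for $r_V^*$.

By rescaling, it suffices to prove the first bound at $x=0$ when $d(0)=1$. Put $M=|V(0)|$, $g=V'/2V$ and $e=r_V-|V|+g$. On $[-\frac12,0]$, $|V|$ is comparable to $M$, and $g,g'$ are $O(1)$. By (5.2), $e=O(1+M)$ on $[-\frac14,0]$, which suffices when $M$ is bounded. For large $M$ use the equation
$$e'+(r_V+|V|-g)\,e=g'-g^2.$$
The coefficient of $e$ is at least $cM$, so $|e(0)|\le CM\exp(-cM/4)+C/M\le C'/M$. This proves (5.3).

In particular $I(V)=\int_{\mathbb R}k_V$ converges, and it is invariant under the rescalings above.

*Step 2: the Wronskian.* Let $z\ge0$ and $V=Q(\cdot,z)$. By convexity, $\psi^\pm=\psi_z^\pm$ are positive and monotone on $\mathbb R$. So $r_V=(\log\psi^-)'$ and $r_V^*=-(\log\psi^+)'$. With $\rho=r_V+r_V^*$ we have $W=\rho\,\psi^+\psi^-$, and $\rho\sim2|V|$ at infinity. By Lemma 5.1, as $X\to\infty$,
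$$\exp\int_{-X}^X\rho=\frac{W^2}{\rho(X)\psi^+(X)^2\,\rho(-X)\psi^-(-X)^2}\sim\frac{W^2}4\exp\Big(2\int_{-X}^X|V|-2bz^m\Big).$$
Therefore
$$W(z)=2\exp\big(bz^m+I(Q(\cdot,z))\big).\tag{5.4}$$

For the polynomial $x^{n-1}$, and with $\nu=1/(2n)$, the decaying solution is $\psi^+=(2x/\pi n)^{1/2}K_\nu(x^n/n)$ on $x>0$. The Bessel function satisfies
$$2K_\nu(\tau)=\Gamma(\nu)(\tau/2)^{-\nu}+\Gamma(-\nu)(\tau/2)^\nu+O(\tau^{2-\nu})\qquad(\tau\to0^+).$$
So the Wronskian for this polynomial is
$$-2\psi^+(0)\,\partial_x\psi^+(0)=-\frac{\Gamma(\nu)\Gamma(-\nu)}{\pi n}=\frac2{\sin(\pi/2n)}.$$
Taking $n=m$ gives the value of $W(0)$. By (5.4) we also obtain $I(x^{n-1})=-\log\sin(\pi/2n)$.

*Step 3: the limit.* Now let $V=Q(\cdot,1)$ and $\mu=z^m$, so that $I(Q(\cdot,z))=I(\mu V)$ by rescaling. Let $x_j$ be the real zeros of $V$, and put $\ell_j=\mu^{-1/n_j}$. By (5.3), the complement of the intervals $|x-x_j|\le R\ell_j$ contributes $O(\mu^{-1}+\sum_jR^{-n_j})$ to $I(\mu V)$.

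For large $\mu$ these intervals are disjoint. The $j$-th contributes $\int_{-R}^Rk_{V_j}$, where
$$V_j(x)=\mu\ell_jV(x_j+\ell_jx)\longrightarrow\gamma_jx^{n_j-1},\qquad\gamma_j\ne0.$$
By (5.2), the Arzelà–Ascoli theorem and the uniqueness in Step 1, $k_{V_j}$ converges locally uniformly to $k_{\gamma_jx^{n_j-1}}$. Let $\mu\to\infty$ and then $R\to\infty$, and remove $\gamma_j$ by rescaling. This gives
$$I(\mu V)\to\sum_jI(x^{n_j-1})=-\sum_j\log\sin\frac{\pi}{2n_j}.$$
Together with (5.4), this proves the lemma. $\square$

## 6. COMMENTS

1. The framework of Sections 2 and 3 is Christ's [6]. This includes the coordinates, the scaling, the spaces $\mathcal H^k$, the model operator and its gauge transformation, and the eigenvalue-free cone. So is the plan of reaching a contradiction from holomorphy in $s$. All the facts needed have been proved here, and no lemma of [6] is assumed. Estimates like Lemma 3.2 go back to Oleĭnik and Radkevič [11]. The proof of Lemma 3.1(2) is the dilation argument of Aguilar and Combes [1].

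2. The principle that differentiation acts like multiplication at a maximum point comes from Wiman–Valiron theory [8]. The relation between $\phi$ and $\sigma_\phi$ is familiar from Sjöstrand's weighted spaces [17]. The contribution of Section 4 is to combine these with the Phragmén–Lindelöf argument. This replaces Lemmas 3.5 and 4.1–4.3 and all of Section 9 of [6].

3. Finding eigenvalues as zeros of a Wronskian of finite order is the strategy of [5], [6]. Lemma 5.1 is classical; see [12, Chapter 6] and [16]. Connection formulas across multiple turning points, of which the limit in Lemma 5.2 is an instance, are due to Olver [13]. The additional step here is to compare that limit with $W(0)$ and to solve (5.1) arithmetically.

4. We have not reproved Grušin's sufficiency theorem, or the microlocal result for $(X_1+iX_2)(X_1-iX_2)$ in [6, Theorem 1.8]. Neither is used in the proofs above.
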